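\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathrsfs,enumerate,esint}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
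\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Spin}{Spin}

\title[Uniqueness of tangents for instantons]{Instantons in higher dimensions: a \L ojasiewicz inequality with bubbling, and uniqueness of tangents outside codimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $\omega$-anti-self-dual connection in dimension $n\ge7$ with closed Chern--Weil form has unique tangent cones outside a set of Hausdorff dimension at most $n-7$, with a logarithmic rate of convergence. The same holds for weak limits of such connections. In particular, the exceptional set has dimension zero for $G_2$-instantons and at most one for $\Spin(7)$-instantons. Nothing is assumed about the tangent cones: their links may be singular, and curvature may concentrate along the blow-up. The main tool is a global \L ojasiewicz inequality on the five-sphere whose constant depends only on the rank, the exponent and an energy bound.
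\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The general setting: instantons in higher dimensions}
This article concerns the uniqueness of tangent cones for instantons when no a priori information on the cone is available. The question is local, so we work on an open set $\Omega\subset\R^n$ with a smooth Riemannian metric $g$ and a smooth $(n-4)$-form $\omega$, which need not be closed. Let $G\subset U(N)$ be a compact Lie group, with the inner product $\langle X,Y\rangle=-\tr(XY)$ on its Lie algebra. A $G$-connection $A$ is \emph{$\omega$-anti-self-dual}, or \emph{$\omega$-ASD}, if
\begin{equation}\label{eq:asd}
*F_A=-F_A\wedge\omega.
\end{equation}
We assume throughout the algebraic bound used in \cite{CP}:
\begin{equation}\label{eq:bound}
q(\beta):=|\beta|^2+\langle\beta,*(\beta\wedge\omega)\rangle\ge0\qquad\text{for every $2$-form }\beta.
\end{equation}
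Extending $q$ to Lie algebra valued forms by summing over components, \eqref{eq:asd} reads $q(F_A)=0$. The bound holds for the Hermitian Yang--Mills, $G_2$-instanton and $\Spin(7)$-instanton equations, with or without torsion.

These equations underlie the program of Donaldson, Thomas and Segal \cite{DT,DS}, in which singular solutions are a basic difficulty. By work of Uhlenbeck, Nakajima \cite{Nak} and Tian \cite{Tian}, extended to non-closed $\omega$ by Chen and Wentworth \cite{CW}, a sequence of smooth instantons with bounded energy subconverges to a pair. The pair consists of a singular connection and a measure, which records the energy lost by bubbling in codimension four. The tangent cones of such a pair are pairs of the same kind. One would like to know that they do not depend on the sequence of scales.

Two kinds of results are known. For Hermitian Yang--Mills connections on complex manifolds, uniqueness was proved by Chen and Sun \cite{CS1,CS2,CS3}; see also \cite{JSW,CW}. These proofs rely on reflexive sheaves, which have no counterpart in exceptional geometry. Outside complex geometry, Yang \cite{Yang} proved uniqueness at an isolated singularity with $|F_A|\le C|x|^{-2}$. Caniato and Parise \cite{CP} proved it for $\omega$-ASD connections when one tangent cone has a smooth link and is attained without loss of energy.

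These last two theorems do not reach the typical singularities in dimension $n\ge7$. The product of a singular Hermitian Yang--Mills connection on a threefold with $\R^{n-6}$ has a singular set of dimension $n-6$, the largest that Tian \cite{Tian} conjectured to occur. At a typical point of a singular set of this size, some tangent cone splits off $\R^{n-6}$, so its singularity is not isolated. Bubbling cannot be excluded either: in the examples of \cite{CS2} the tangent connection is flat, and the whole density is carried by the bubbling set.

\subsection{Statement of the main results}
Following \cite{Tian}, a connection $A$ on an $n$-manifold is \emph{admissible} if it is a smooth connection on a principal $G$-bundle over the complement of a closed set $S_A$ of locally finite $\Haus^{n-4}$ measure, and $F_A\in L^2_{\mathrm{loc}}$. We call it \emph{closed} if the locally integrable $4$-form
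\[
Q_A:=\tr(F_A\wedge F_A)
\]
is closed in the sense of distributions. We write $A_k\to A$ if, for every open set $O$ compactly contained in the complement of $S_A$, there are smooth bundle isomorphisms $u_k$ over $O\smallsetminus S_{A_k}$ such that $u_k^*A_k-A\to0$ in $C^1(O\smallsetminus S_{A_k})$.

\begin{definition}\label{def:ideal}
An \emph{ideal $\omega$-ASD connection} on $\Omega$ is a pair $(A,\mu)$, where $A$ is admissible and $\mu$ is a Radon measure, such that near every point there are closed admissible connections $A_k$ with
\[
A_k\to A,\qquad |F_{A_k}|^2\vol_g\rightharpoonup\mu,\qquad \int q(F_{A_k})\vol_g\to0.
\]
\end{definition}

\begin{remark}\label{rem:class}
The definition covers the following cases.
\begin{enumerate}[(a)]
\item Every weak limit of smooth $\omega$-ASD connections with bounded energy, in the sense of \cite{Tian,CW}.
\item Every admissible $\omega$-ASD connection of class $W^{1,2}_{\mathrm{loc}}\cap L^4_{\mathrm{loc}}$, with $\mu=|F_A|^2\vol_g$. This is the class of \cite{CP}. The form $Q_A$ is closed by mollification, and one takes $A_k=A$.
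\item Every $\omega$-ASD connection of locally finite energy on a bundle over $\Omega\smallsetminus S$, where $S$ is closed and $\Haus^{n-5}(S)=0$. Here $Q_A$ is closed by Fubini's theorem, since almost every translate of a given $5$-plane misses $S$.
\end{enumerate}
\end{remark}

Let $\tau_{x,r}(z):=x+rz$, $A_{x,r}:=\tau_{x,r}^*A$ and $\mu_{x,r}(E):=r^{4-n}\mu(\tau_{x,r}(E))$. A \emph{tangent cone} at $x$ is a pair $(A_\infty,\mu_\infty)$ on $\R^n$, with $A_\infty$ admissible, such that $A_{x,r_i}\to A_\infty$ and $\mu_{x,r_i}\rightharpoonup\mu_\infty$ for some $r_i\downarrow0$. For the existence of tangent cones see \cite{Tian,TT,CW}; our arguments do not use it. We compare two pairs on the unit ball by
\[
d\big((A,\mu),(A',\mu')\big):=\inf_u\|u^*A'-A\|_{L^2(B_1)}+\sup_\phi\Big|\int\phi\,d\mu-\int\phi\,d\mu'\Big|.
\]
Here $u$ ranges over $W^{1,2}_{\mathrm{loc}}$ bundle isomorphisms over $B_1\smallsetminus(S_A\cup S_{A'})$, and $\phi$ over functions in $C^1_c(B_1)$ with $|\nabla\phi|\le1$. The density $\Theta(x)$ of $\mu$ is recalled in Section \ref{sec:prelim}.

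\begin{theorem}[Uniqueness of tangents]\label{thm:main}
Let $n\ge7$, let $\omega$ satisfy \eqref{eq:bound}, and let $(A,\mu)$ be an ideal $\omega$-ASD connection on $\Omega$. There is a set $Z\subset\Omega$ with
\[
\dim_{\Haus}Z\le n-7
\]
such that the following hold at every $x\in\Omega\smallsetminus Z$.
\begin{enumerate}[(i)]
\item Any two tangent cones at $x$ have the same measure, and their connections are smoothly gauge equivalent where both are defined.
\item For every $\sigma\in(0,1/2)$ there are $C,r_0>0$, depending on $x$, such that
\[
d\big((A_{x,r},\mu_{x,r}),(A_{x,s},\mu_{x,s})\big)\le C|\log r|^{-\sigma}\qquad\text{for }0<s<r<r_0.
\]
\item $\Theta(x)\in\frac{4\pi^2}{N!}\Z$. The tangent measure is invariant under translations along an $(n-6)$-plane $V$. The curvature of the tangent connection annihilates $V$, and is primitive of type $(1,1)$ for an orthogonal complex structure on $V^\perp$.
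\end{enumerate}
\end{theorem}

Part (i) includes the uniqueness of the bubbling locus of the blow-up, with its multiplicities. Applying the theorem in charts gives the following.

\begin{corollary}[Exceptional geometries]\label{cor:G2}
Consider a $G_2$-instanton on a manifold with a $G_2$-structure, or a $\Spin(7)$-instanton on a manifold with a $\Spin(7)$-structure, in any of the classes of Remark \ref{rem:class}. Its tangent cones are unique outside a set of Hausdorff dimension zero in the first case, and at most one in the second.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} gives uniqueness at $\Haus^{n-6}$-almost every point, with one dimension to spare. It is a gauge theoretic counterpart of the $\Haus^{m-2}$-almost everywhere uniqueness for $m$-dimensional area minimizing currents, due to De Lellis, Minter and Skorobogatova \cite{DMS} and to Krummel and Wickramasekera \cite{KW}. We do not prove uniqueness at every point. For instance, $Z$ contains the points of a $G_2$-instanton at which no tangent cone splits off a line. When the link there is smooth and no bubbling occurs, one is in the situation studied in \cite{Yang,CP}.
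\end{remark}

\subsection{\L ojasiewicz inequalities}
Since Simon's work \cite{Sim83}, uniqueness of tangent cones has usually been derived from a \L ojasiewicz inequality for the energy of the link, or from an epiperimetric inequality as in \cite{CP}. The standard proofs reduce the problem to finite dimensions near a smooth link. Simon \cite{Sim95} also applied his inequality to the smooth cross-section of a cylindrical cone, and obtained almost everywhere results for minimizing harmonic maps. Recent theorems on singular links concern special cones, such as the cylinder over the Simons cone \cite{C33} or special Lagrangian cones with immersed link \cite{Li}.

In our problem the link of the cross-section lives on $\Sph^5$. It may bubble along several circles at unrelated scales, so there is no smooth connection around which to perturb. We prove instead an inequality for all connections of bounded energy.

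Let $\Sph^5\subset\C^3$ be the unit sphere, $\xi(p):=ip$ the Hopf field, and $\alpha$ the dual $1$-form. Orient $\Sph^5$ by $\alpha\wedge d\alpha\wedge d\alpha$. For a $2$-form $F$, let $F^+$ be the self-dual part of its restriction to $\ker\alpha$, with the complex orientation. The energy $\YM(B):=\int|F_B|^2$ splits as
\begin{equation}\label{eq:split}
\YM(B)=\chi(B)+\cD(B),\qquad \chi(B):=\int_{\Sph^5}\alpha\wedge Q_B,\qquad \cD(B):=\int_{\Sph^5}|\iota_\xi F_B|^2+2|F_B^+|^2.
\end{equation}
The connections with $\cD(B)=0$ are the links of Hermitian Yang--Mills cones. They are also called contact instantons, and $\chi$ is the Chern--Simons type functional of \cite{KZ}.

\begin{theorem}[\L ojasiewicz inequality with bubbling]\label{thm:loj}
For every $N\in\mathbb N$, $E_0>0$ and $\theta\in(0,2/3)$ there is $C=C(N,E_0,\theta)$ with the following property. If $B$ is a closed admissible $U(N)$-connection on $\Sph^5$ with $\YM(B)\le E_0$, then
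\[
\dist\Big(\chi(B),\frac{8\pi^3}{N!}\Z\Big)\le C\,\cD(B)^\theta.
\]
\end{theorem}

The connection $B$ satisfies no equation, and need not be close to a solution in any strong norm. What matters for uniqueness is that $\theta$ may exceed $1/2$.

\subsection{Ideas of the proofs and structure of the article}
Section \ref{sec:prelim} contains the stationarity and monotonicity formulas for ideal connections.

The proof of Theorem \ref{thm:loj} starts by writing $\chi(B)$ as an average of Chern--Simons invariants of the $3$-spheres cut out by complex planes. Most of these spheres stay away from the concentration of curvature, and the Yang--Mills energy is subcritical on them. There the Chern--Simons invariant can be computed modulo integers from the holonomy around the Hopf circles. This computation follows the caloron correspondence \cite{GM}, and is a quantitative form of the description of Hermitian Yang--Mills cones in \cite{JSW,CS1}. A weak $L^2$ estimate on the space of planes then shows that the integer is the same for most planes, and that the remaining planes contribute little. These tools are prepared in Section \ref{sec:tools}, and the theorem is proved in Section \ref{sec:loj}.

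In Section \ref{sec:slicing} we slice by $5$-spheres. This bounds the distance of the density ratio from $\frac{4\pi^2}{N!}\Z$ by a power of the failure of dilation invariance and of translation invariance along an $(n-6)$-plane. In Section \ref{sec:unique} we show that, outside a set of dimension $n-7$, this failure is small at sufficiently many scales. Here we use the covering argument of Cheeger and Naber \cite{CN}, adapted to connections in \cite{Wang}, with a threshold that tends to zero as the number of scales grows. Each use of the argument improves the decay rate of the density ratio, and finitely many uses give a summable rate. Appendix \ref{sec:app} turns this decay into uniqueness.

\section{Preliminaries on ideal $\omega$-ASD connections}\label{sec:prelim}
Fix an ideal $\omega$-ASD connection $(A,\mu)$. It suffices to prove Theorem \ref{thm:main} on a small compact neighborhood $K$ of an arbitrary point. After a linear change of coordinates, we may assume that on a neighborhood of $K$ the eigenvalues of $g$ lie in $[1/2,2]$ and the sequence $A_k$ is defined. Balls are Euclidean. Constants may depend on $g$, $\omega$, $\mu$, $N$ and $K$.

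Write $F_k:=F_{A_k}$. After passing to a subsequence,
\[
\langle\iota_{\partial_i}F_k,\iota_{\partial_j}F_k\rangle\vol_g\rightharpoonup\nu_{ij}.
\]
For vector fields $X,Y$ set $\nu(X,Y):=X^iY^j\nu_{ij}$. This is a nonnegative symmetric form with values in measures, and
\[
g^{ij}\nu_{ij}=2\mu,\qquad |\iota_XF_A|^2\vol_g\le\nu(X,X).
\]
The next two statements are versions of well known formulas; compare \cite{Price,Tian,CW,CP}.

\begin{lemma}[Almost stationarity]\label{lem:stat}
For every $C^1$ vector field $X$ compactly supported near $K$,
\begin{equation}\label{eq:stat}
\Big|\int\partial_jX^j\,d\mu-2\int\nu(\nabla X^j,\partial_j)\Big|\le C\int|X|\,d\mu,
\end{equation}
where $\nabla X^j$ is the $g$-gradient of the function $X^j$.
\end{lemma}
\begin{proof}
Let $DX\cdot\beta:=dX^j\wedge\iota_{\partial_j}\beta$, a derivation of the algebra of forms. Cartan's formula gives $d\iota_X\omega=DX\cdot\omega+O(|X|)$. Since $Q_{A_k}$ is closed,
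\[
\Big|\int Q_{A_k}\wedge(DX\cdot\omega)\Big|\le C\int|X||F_k|^2.
\]
By the derivation property, the integrand equals
\[
(\partial_jX^j)\,Q_{A_k}\wedge\omega-2\tr\big((DX\cdot F_k)\wedge F_k\big)\wedge\omega.
\]
By \eqref{eq:bound}, $|F_k+*(F_k\wedge\omega)|^2\le Cq(F_k)$. Hence, for every Lie algebra valued $2$-form $\beta$,
\[
\tr(\beta\wedge F_k)\wedge\omega=\big(\langle\beta,F_k\rangle+O(|\beta|\,q(F_k)^{1/2})\big)\vol_g.
\]
Finally $\langle DX\cdot F_k,F_k\rangle=\langle\iota_{\partial_j}F_k,\iota_{\nabla X^j}F_k\rangle$. Now let $k\to\infty$.
\end{proof}

Let $R_x(z):=z-x$. Taking $X=\phi R_x$ in \eqref{eq:stat} gives
\begin{equation}\label{eq:radial}
\Big|\int\big((n-4)\phi+d\phi(R_x)\big)\,d\mu-2\int\nu(\nabla\phi,R_x)\Big|\le C\int|\phi||R_x|\,d\mu.
\end{equation}
Fix a smooth function $\eta$ on $[0,\infty)$ with $\eta'<0$ on $[0,1)$, $\eta=0$ on $[1,\infty)$ and $\int_{\R^{n-4}}\eta(|t|^2)\,dt=1$. With $|\cdot|_x$ the norm of $g(x)$, put
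\[
\Theta(x,r):=r^{4-n}\int\eta\Big(\frac{|R_x|_x^2}{r^2}\Big)\,d\mu,\qquad \cW(x,r):=r+r^{2-n}\int_{B_r(x)}\nu(R_x,R_x).
\]
With this normalization, the product of a charge one instanton with $\R^{n-4}$ has density $8\pi^2$ at infinity.

\begin{proposition}[Almost monotonicity formula]\label{prop:mono}
There are $r_*,C_0,C>0$ such that the following hold for $x\in K$ and $0<r\le100r_*$. We have $\mu(B_r(x))\le Cr^{n-4}$, the limit $\Theta(x):=\lim_{r\downarrow0}\Theta(x,r)$ exists, and
\[
f(x,r):=\Theta(x,r)-\Theta(x)+C_0r
\]
is positive, bounded and increasing in $r$. Moreover, for $r\le20r_*$,
\begin{equation}\label{eq:pinch}
\cW(x,r)\le C\big(f(x,4r)-f(x,2r)\big).
\end{equation}
\end{proposition}
\begin{proof}
Use \eqref{eq:radial} with $\phi=\eta(|R_x|_x^2/r^2)$, for which $\nabla\phi=2r^{-2}\eta'\,(R_x+O(|R_x|^2))$. We obtain
\begin{equation}\label{eq:mono}
r\partial_r\Theta=4r^{2-n}\int|\eta'|\,\nu(R_x,R_x)+O(r)\Big(\Theta+r^{4-n}\int|d\phi(R_x)|\,d\mu\Big).
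\end{equation}
The last term in the bracket equals $r\partial_r\Theta+(n-4)\Theta$. Thus $\partial_r\Theta\ge-C\Theta$. It follows that $\Theta(x,r)$ is bounded, which gives the bound on $\mu(B_r(x))$. The error in \eqref{eq:mono} is therefore $O(r)$, and for $C_0$ large
\[
r\partial_r(\Theta+C_0r)\ge r+4r^{2-n}\int|\eta'|\,\nu(R_x,R_x).
\]
Integrating over the radii between $2r$ and $4r$ gives \eqref{eq:pinch}.
\end{proof}

\section{The averaging lemma and Chern--Simons invariants of three-spheres}\label{sec:tools}

\subsection{Averaging over complex planes}
Let $\cP\cong\C\mathbb P^2$ be the space of complex $2$-planes $L\subset\C^3$, with its invariant probability measure. The sphere $S_L:=L\cap\Sph^5$ is a union of Hopf circles. We orient it by $\alpha\wedge d\alpha=2\vol_{S_L}$.

For a $2$-form $\beta$ on $\Sph^5$ let $\Lambda\beta:=\beta(e_1,ie_1)+\beta(e_2,ie_2)$, where $e_1,e_2$ is a unitary basis of $\ker\alpha$. Then $|\Lambda\beta|\le\sqrt2|\beta^+|$. The mean of $\beta(e,ie)$ over unit vectors $e\in\ker\alpha$ is $\Lambda\beta/2$. By invariance, for integrable $u$ and $\beta$,
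\begin{equation}\label{eq:crofton}
\int_\cP\int_{S_L}u\,dL=2\pi^2\fint_{\Sph^5}u,\qquad \int_\cP\int_{S_L}\alpha\wedge\beta\,dL=\pi^2\fint_{\Sph^5}\Lambda\beta.
\end{equation}
For $I\in L^1(\cP)$ let $\bar I$ be its mean, and define the seminorm
\[
[I]:=\sup_{\cZ\subset\cP}|\cZ|^{-1/2}\int_\cZ|I-\bar I|.
\]
For $v\in\Sph^5$ let $\Sigma_v:=\{p\in\Sph^5:\langle p,v\rangle_\C\in[0,1]\}$. This is a $4$-dimensional hemisphere. We orient it so that its boundary is $S_L$, where $L=v^\perp$.

\begin{lemma}[Averaging lemma]\label{lem:avg}
\hfill
\begin{enumerate}[(i)]
\item Let $Q$ be a closed $4$-form on $\Sph^5$ of class $L^1$. There is $c_Q\in L^1(\cP)$ such that $c_Q(v^\perp)=\int_{\Sigma_v}Q$ for almost every $v$, and
\[
\bar c_Q=\frac1{2\pi}\int_{\Sph^5}\alpha\wedge Q,\qquad [c_Q]\le C\|\iota_\xi Q\|_{L^1}.
\]
If $Q=d\vartheta$ with $\vartheta\in L^1$, then $c_Q(L)=\int_{S_L}\vartheta$ for almost every $L$.
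\item If $u\in W^{1,2}(\Sph^5)$ and $I(L):=\int_{S_L}u$, then $[I]\le C\|\nabla u\|_{L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By invariance, the maps $Q\mapsto(v\mapsto\int_{\Sigma_v}Q)$ and $\vartheta\mapsto(L\mapsto\int_{S_L}\vartheta)$ are bounded from $L^1$ to $L^1$. Mollifying by convolution over $U(3)$, we may therefore assume that $Q=d\vartheta$ with $\vartheta$ smooth, and set $c_Q(L):=\int_{S_L}\vartheta$.

On $S_L$ we have $\vartheta=\alpha\wedge\iota_\xi\vartheta$. On $\Sph^5$, whose volume is $\pi^3$, we have $d\alpha\wedge\vartheta=2\Lambda(\iota_\xi\vartheta)\vol$. So \eqref{eq:crofton} and Stokes' theorem give the formula for $\bar c_Q$.

The derivative of $c_Q$ along $X\in\mathfrak u(3)$ is $\int_{S_L}\iota_XQ$. Since $\xi$ is tangent to $S_L$,
\[
|\nabla c_Q|(L)\le C\int_{S_L}|\iota_\xi Q|.
\]
The planes containing a given $p\in\Sph^5$ form a $2$-sphere $\cP_p$ in the $4$-manifold $\cP$. The Riesz potential estimate and Fubini's theorem give
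\begin{align*}
|c_Q(L)-\bar c_Q|&\le C\int_\cP\frac{|\nabla c_Q|(L')}{\dist(L,L')^3}\,dL'
\le C\int_{\Sph^5}|\iota_\xi Q|(p)\int_{\cP_p}\frac{d\Haus^2(L')}{\dist(L,L')^3}\,dp\\
&\le C\int_{\Sph^5}\frac{|\iota_\xi Q|(p)}{\dist(L,\cP_p)}\,dp.
\end{align*}
The $t$-neighborhood of $\cP_p$ has measure at most $Ct^2$. Hence $\int_\cZ\dist(L,\cP_p)^{-1}dL\le C|\cZ|^{1/2}$, and the bound on $[c_Q]$ follows.

(ii) By Cauchy--Schwarz and \eqref{eq:crofton}, $[I]\le\|I-\bar I\|_{L^2}\le C\|u-\fint u\|_{L^2}$. Conclude by the Poincar\'e inequality.
\end{proof}

\begin{lemma}[Rounding]\label{lem:round}
Let $I,e\in L^1(\cP)$ with $e\ge0$. Suppose that $\dist(I,\Z)\le e$ outside a set $\cB$ with $|\cB|\le1/2$. Then
\[
\dist(\bar I,\Z)\le C\big([I]^2+[I]\,|\cB|^{1/2}+\bar e\big).
\]
\end{lemma}
\begin{proof}
We may assume $[I],\bar e\le1/100$. Then $|I-\bar I|+e\le1/25$ at some point outside $\cB$, so $|\bar I-k|\le1/25$ for an integer $k$. By the definition of $[I]$, the set $\{|I-\bar I|>1/4\}$ has measure at most $16[I]^2$. Let $\cZ$ be its union with $\cB$, so that $|\cZ|\le3/4$. Outside $\cZ$ the integer nearest to $I$ is $k$, and so $|I-k|\le e$. Therefore
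\[
(1-|\cZ|)\,|\bar I-k|=\Big|\int_{\cP\smallsetminus\cZ}(I-k)+\int_\cZ(I-\bar I)\Big|\le\bar e+[I]\big(4[I]+|\cB|^{1/2}\big).\qedhere
\]
\end{proof}

\subsection{Chern--Simons invariants and Hopf holonomy}
For a smooth unitary connection $B$ on a bundle over $\Sph^3$, let
\[
\CS(B):=\int_{\Sph^3}\tr\Big(B\wedge dB+\frac23B\wedge B\wedge B\Big)\in\R/4\pi^2\Z,
\]
computed in any trivialization. It satisfies
\begin{equation}\label{eq:CS}
\CS(B+a)-\CS(B)=\int_{\Sph^3}\tr\Big(2a\wedge F_B+a\wedge d_Ba+\frac23a\wedge a\wedge a\Big).
\end{equation}
On a closed $4$-manifold, $Q_B/8\pi^2$ represents $c_2-c_1^2/2$. So if $B$ extends over a compact oriented $4$-manifold $X$ with boundary $\Sph^3$, then $\CS(B)\equiv\int_XQ_B$ modulo $4\pi^2\Z$.

\begin{lemma}\label{lem:lift}
Let $B$ be a closed admissible connection on $\Sph^5$. For almost every $L$, the sphere $S_L$ misses $S_B$ and $c_{Q_B}(L)\equiv\CS(B|_{S_L})$ modulo $4\pi^2\Z$.
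\end{lemma}
\begin{proof}
Since $\Haus^1(S_B)<\infty$, the planes meeting $S_B$ form a set of dimension at most $3$. The pairs $(p,v)$ with $p\in S_B\cap\Sigma_v$ form a set of finite $\Haus^5$ measure. By Eilenberg's inequality \cite[2.10.25]{Fed}, almost every $\Sigma_v$ meets $S_B$ in finitely many points. Also, $B$ has finite energy on almost every $\Sigma_v$.

We treat the punctures as in \cite{Uh85}. Around each of them there are $3$-spheres in $\Sigma_v$, of radii $t_i\to0$, on which $t_i\int|F_B|^2\to0$. After rescaling, Uhlenbeck's compactness theorem \cite{Uh82} shows that the restrictions of $B$ subconverge weakly in $W^{1,2}$, modulo gauge, to a flat connection on $\Sph^3$. Their Chern--Simons invariants thus tend to $0$. Remove the corresponding balls from $\Sigma_v$ and let $i\to\infty$.
\end{proof}

For a connection $B$ on $\Sph^3$ or $\Sph^5$, let $U(p)$ be the parallel transport along $t\mapsto e^{it}p$, $0\le t\le2\pi$. It is a unitary endomorphism of the fiber at $p$, and $\nabla_\xi U=0$. We use the Hilbert--Schmidt norm on endomorphisms. The formula for the variation of holonomy gives $|\nabla U|(p)\le\int_0^{2\pi}|\iota_\xi F_B|(e^{it}p)\,dt$. Hence
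\begin{equation}\label{eq:hol}
\|\nabla U\|_{L^s}\le2\pi\|\iota_\xi F_B\|_{L^s},\qquad 1\le s\le\infty.
\end{equation}
We need two facts on unitary matrices; see \cite{Bha}. First, $|\psi(U)-\psi(U')|\le\Lip(\psi)|U-U'|$ for every function $\psi$ on the unit circle. In particular $|\nabla\psi(U)|\le\Lip(\psi)|\nabla U|$. Second, by the Hoffman--Wielandt theorem, the eigenvalues of $U$ and $U'$ can be matched so that corresponding ones differ by at most $|U-U'|$.

Let $h,\psi$ be smooth real functions on the unit circle, and let $B$ be a smooth connection on $\Sph^3$. Put $H:=h(U)$ and $\Pi:=\psi(U)$, and define
\begin{align}
I_0(B)&:=\frac1{4\pi^2}\Big(\CS(B)+2\int_{\Sph^3}\alpha\wedge\tr(iHF_B)-2\int_{\Sph^3}\tr H^2\Big)\in\R/\Z,\label{eq:I0}\\
I_\psi(B)&:=\frac1{4\pi^2}\Big(\int_{\Sph^3}\alpha\wedge\tr(i\Pi F_B)-2\int_{\Sph^3}\tr(\Pi H)\Big)\in\R.\label{eq:Ipsi}
\end{align}

\begin{lemma}[Approximate integrality]\label{lem:int}
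Suppose that $e^{2\pi ih(\zeta)}=\zeta$ and $\psi(\zeta)\in\{0,1\}$ for every eigenvalue $\zeta$ of every $U(p)$. Then, with $C=C(N)$,
\[
\dist(I_0(B),\Z)\le C(1+\Lip h)^2\|\iota_\xi F_B\|_{L^2}^2,\qquad \dist(I_\psi(B),\Z)\le C(\Lip\psi)^2\|\iota_\xi F_B\|_{L^2}^2.
\]
\end{lemma}
\begin{proof}
Let $B':=B+iH\alpha$. Since $\nabla_\xi H=0$, the Hopf holonomy of $B'$ is $Ue^{-2\pi iH}=1$. Moreover,
\[
F_{B'}=F_B+i\nabla H\wedge\alpha+iH\,d\alpha,\qquad \iota_\xi F_{B'}=\iota_\xi F_B-i\nabla H.
\]
By \eqref{eq:CS}, $\CS(B')=4\pi^2I_0(B)$.

Parallel transport for $B'$ lifts the Hopf action to a circle action on the bundle. Let $\bar B$ be the average of $B'$ under this action. It is pulled back from $\Sph^2$. Hence it extends over the disc bundle bounded by $\Sph^3$ with vanishing Chern--Weil form, and $\CS(\bar B)=0$.

The form $b:=B'-\bar B$ has mean zero under the circle action. It satisfies $\iota_\xi b=0$ and $\mathcal L_\xi b=\iota_\xi F_{B'}$. Wirtinger's inequality gives $\|b\|_{L^2}\le\|\iota_\xi F_{B'}\|_{L^2}$. Apply \eqref{eq:CS} to $\bar B$ and $b$. Since $\iota_\xi b=0$ and $\iota_\xi F_{\bar B}=0$, the contraction of the integrand with $\xi$ is $-\tr(b\wedge\mathcal L_\xi b)$. Thus
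\[
\dist(\CS(B'),4\pi^2\Z)\le C\|\iota_\xi F_{B'}\|_{L^2}^2,
\]
and the first estimate follows from \eqref{eq:hol}.

The endomorphism $\Pi$ is a smooth orthogonal projection. It commutes with $H$ and is parallel along the Hopf circles. So $B'$ induces a connection with trivial Hopf holonomy on the determinant of the image of $\Pi$. Write this connection as $d-ia$ in a trivialization. The integral of $a$ over a Hopf circle is a constant in $2\pi\Z$, and therefore
\[
\int_{\Sph^3}\alpha\wedge da=\int_{\Sph^3}d\alpha\wedge a\in4\pi^2\Z.
\]
The Gauss equation gives $da=i\tr(\Pi F_{B'}+\Pi\,\nabla\Pi\wedge\nabla\Pi)$. So the same integral equals $4\pi^2I_\psi(B)+O(\|\nabla\Pi\|_{L^2}^2)$. Use \eqref{eq:hol} again.
\end{proof}

The hypothesis of Lemma \ref{lem:int} is pointwise, whereas \eqref{eq:hol} controls the holonomy only in $W^{1,2}(\Sph^2)$. We bridge the gap by a very short Yang--Mills flow.

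\begin{lemma}[Smoothing]\label{lem:smooth}
There are $\eps_0,C>0$, depending only on $N$, with the following property. Let $0<\eps<\eps_0$ and let $B$ be a smooth connection on $\Sph^3$ with $\|F_B\|_{L^2}\le\eps^{-1}$. Then there is a smooth connection $\tilde B$ on the same bundle, with Hopf holonomy $\tilde U$, such that
\[
\|\tilde U-U\|_{L^2}\le C\eps^9,\qquad \|F_{\tilde B}\|_{L^\infty}\le C\eps^{-16},\qquad \|\iota_\xi F_{\tilde B}\|_{L^2}^2\le\|\iota_\xi F_B\|_{L^2}^2+C\eps^2.
\]
If $|h|,|\psi|\le2$ and $\Lip h,\Lip\psi\le\eps^{-1}$, then $I_0$ and $I_\psi$ change by at most $C\eps^7$ when $B$ is replaced by $\tilde B$.
\end{lemma}
\begin{proof}
The flow $\partial_tB_t=-d_{B_t}^*F_t$ with $B_0=B$ has a smooth solution for all time on a closed $3$-manifold \cite{Rade}. Put $T:=\eps^{20}$ and $\tilde B:=B_T$. The energy identity gives
\[
\|F_t\|_{L^2}\le\eps^{-1},\qquad \int_0^T\|\partial_tB_t\|_{L^2}\,dt\le\eps^9.
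\]
Hence $a:=\tilde B-B$ satisfies $\|a\|_{L^2}\le\eps^9$, so that $\|\tilde U-U\|_{L^2}\le C\eps^9$. The Chern--Simons invariant changes by at most $C\eps^8$.

The curvature satisfies $\partial_tF=-\nabla^*\nabla F+O(|F|+|F|^2)$. The scalar heat semigroup maps $L^2$ to $L^\infty$ with norm at most $Ct^{-3/4}$ for $t\le1$. Kato's inequality and Duhamel's formula on $[t/2,t]$ give
\[
\|F_t\|_{L^\infty}\le C\eps^{-1}t^{-3/4}+C\eps^{-1}\int_{t/2}^t(t-s)^{-3/4}\big(1+\|F_s\|_{L^\infty}\big)\,ds.
\]
So $m:=\sup_{t\le T}t^{3/4}\|F_t\|_{L^\infty}$ satisfies $m\le C\eps^{-1}+C\eps^4m$. Thus $m\le C\eps^{-1}$, which gives the $L^\infty$ bound.

Next, pair the equation for $F$ with $\alpha\wedge\iota_\xi F$. Integrate by parts, a second time in the term containing $\nabla\alpha$. This gives
\[
\frac12\frac d{dt}\|\iota_\xi F\|_{L^2}^2\le\int_{\Sph^3}\Big(-|\nabla\iota_\xi F|^2+C|F||\nabla\iota_\xi F|+C|F|^2+C|F|^3\Big)\le C\eps^{-3}t^{-3/4}.
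\]
The integral of the right side over $[0,T]$ is $C\eps^2$.

Finally, let $\phi\in\{h,\psi\}$ and write
\[
\phi(\tilde U)F_{\tilde B}-\phi(U)F_B=\big(\phi(\tilde U)-\phi(U)\big)F_{\tilde B}+\phi(U)(d_Ba+a\wedge a).
\]
Take the trace, wedge with $\alpha$ and integrate. The first term contributes $O(\eps^7)$. After an integration by parts, the second contributes at most
\[
C\|a\|_{L^2}\big(1+\|\nabla\phi(U)\|_{L^2}\big)+C\|a\|_{L^2}^2\le C\eps^7.
\]
The integrals of $\tr H^2$ and $\tr(\Pi H)$ change by $O(\eps^8)$.
\end{proof}

\section{Proof of the \L ojasiewicz inequality on the five-sphere}\label{sec:loj}
Let $B$ be as in Theorem \ref{thm:loj}, and write $F:=F_B$. Let $\eps>0$ satisfy $\cD(B)\le\eps^2$, and put
\[
\gamma:=\eps^\theta.
\]
We must show that $\chi(B)/8\pi^3$ is within $C\gamma^2$ of $\frac1{N!}\Z$. Constants in this section depend on $N$, $E_0$ and $\theta$. We may assume that $\eps$ is small in terms of these. The Hermitian endomorphism $\hat F:=i\Lambda F$ satisfies $\|\hat F\|_{L^2}\le C\eps$.

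\subsection{The reference holonomy}
Let $\hat S$ be the union of the Hopf circles that meet $S_B$. It is compact and has finite $\Haus^2$ measure, so its $2$-capacity is zero. The holonomy $U$ is smooth outside $\hat S$, and $\|\nabla U\|_{L^2}\le C\eps$ by \eqref{eq:hol}.

For almost every pair $p,p'$, the shortest geodesic joining them misses $\hat S$. The distance between the conjugacy classes of $U(p)$ and $U(p')$ is then at most the integral of $|\nabla U|$ along this geodesic. As in the usual proof of the Poincar\'e inequality, the mean square of this distance is at most $C\eps^2$. Fixing a suitable $p'$, we obtain a conjugacy class such that the distance $\varrho(U)$ from $U$ to this class satisfies
\begin{equation}\label{eq:rho}
\|\varrho(U)\|_{L^2(\Sph^5)}\le C\eps.
\end{equation}
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of the class. Some open arc of length $2\pi/N$ contains none of them. Choose a smooth function $h$ with $|h|\le2$ and $\Lip h\le C$, such that $e^{2\pi ih(\zeta)}=\zeta$ outside the middle third of this arc. Put $H:=h(U)$.

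Call a smooth function $\psi$ from the unit circle to $[0,1]$ \emph{adapted} if $\Lip\psi\le\eps^{-1}$ and $\psi$ takes only the values $0$ and $1$ on the closed $\gamma$-neighborhood of $\{\lambda_1,\dots,\lambda_N\}$.

\begin{lemma}\label{lem:two}
We have
\begin{equation}\label{eq:A}
\dist\Big(\frac{\chi(B)}{8\pi^3}+\fint_{\Sph^5}\tr\Big(\frac12H\hat F-H^2\Big),\Z\Big)\le C\eps^{4/3}.
\end{equation}
If $\psi$ is adapted and $M:=1+\Lip\psi$, then
\begin{equation}\label{eq:B}
\dist\Big(\fint_{\Sph^5}\tr\Big(\psi(U)\Big(\frac14\hat F-H\Big)\Big),\Z\Big)\le C\big(M^2\eps^2+M\eps^{4/3}\big).
\end{equation}
\end{lemma}
\begin{proof}
Define real functions $I_0(L)$ and $I_\psi(L)$ on $\cP$ by applying \eqref{eq:I0} and \eqref{eq:Ipsi} to $B|_{S_L}$, with $c_{Q_B}(L)$ in place of $\CS$. By Lemma \ref{lem:lift}, $I_0(L)$ is a lift of $I_0(B|_{S_L})$. By \eqref{eq:crofton} and Lemma \ref{lem:avg}, the means $\bar I_0$ and $\bar I_\psi$ are exactly the quantities in \eqref{eq:A} and \eqref{eq:B}. We check the hypotheses of Lemma \ref{lem:round}.

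\emph{Oscillation.} We have $\|\iota_\xi Q_B\|_{L^1}\le C\eps$. The $2$-form $\beta:=\tr(i\psi(U)F)$ lies in $L^2$. By the Bianchi identity, $d\beta=\tr(i\nabla\psi(U)\wedge F)$ outside $\hat S$. This also holds in the sense of distributions, because $\hat S$ has zero $2$-capacity. Hence
\[
\iota_\xi d(\alpha\wedge\beta)=d\alpha\wedge\iota_\xi\beta-d\beta+\alpha\wedge\iota_\xi d\beta
\]
has $L^1$ norm at most $CM\eps$. The function $\tr(\psi(U)H)$ lies in $W^{1,2}$, and its gradient has $L^2$ norm at most $CM\eps$. The same bounds hold with $h$ in place of $\psi$ and $1$ in place of $M$. Lemma \ref{lem:avg} gives
\[
[I_0]\le C\eps,\qquad [I_\psi]\le CM\eps.
\]

\emph{Integrality on most planes.} Put $\delta_L:=\|\iota_\xi F\|_{L^2(S_L)}$. Call $L$ \emph{good} if it satisfies the conclusion of Lemma \ref{lem:lift} and
\[
\|F\|_{L^2(S_L)}\le\eps^{-1},\qquad \delta_L+\|\varrho(U)\|_{L^2(S_L)}\le\eps^{2/3}.
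\]
By \eqref{eq:crofton}, \eqref{eq:rho} and Chebyshev's inequality, the other planes form a set $\cB$ with $|\cB|\le C\eps^{2/3}$.

Let $L$ be good, and apply Lemma \ref{lem:smooth} to $B|_{S_L}$. The function $w:=\varrho(\tilde U)$ is constant along the Hopf circles, so it is a function on $\Sph^2$. By \eqref{eq:hol},
\[
\|w\|_{W^{1,2}(\Sph^2)}\le C\eps^{2/3},\qquad \|w\|_{W^{1,\infty}(\Sph^2)}\le C\eps^{-16}.
\]
For $s>2$, interpolation and the embedding $W^{1,s}(\Sph^2)\subset C^0$ give
\[
\sup w\le C_s\,\eps^{\frac4{3s}-16(1-\frac2s)}.
\]
The exponent tends to $2/3>\theta$ as $s\downarrow2$. Hence $\sup w\le\gamma$ for small $\eps$.

Every eigenvalue of $\tilde U$ is therefore within $\gamma$ of some $\lambda_i$, and Lemma \ref{lem:int} applies to $\tilde B$. Returning to $B$ by Lemma \ref{lem:smooth}, we find
\[
\dist(I_0(L),\Z)\le C(\delta_L^2+\eps^2),\qquad \dist(I_\psi(L),\Z)\le CM^2(\delta_L^2+\eps^2).
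\]
The mean of $\delta_L^2$ is at most $C\eps^2$. Lemma \ref{lem:round} now gives both estimates.
\end{proof}

\subsection{The eigenvalues are almost roots of unity}
Divide $\lambda_1,\dots,\lambda_N$ into clusters by the equivalence relation generated by $|\lambda_i-\lambda_j|\le4\gamma$. Each cluster has diameter at most $4N\gamma$. Fix a cluster with $N'$ elements, counted with multiplicity, and an element $\lambda$ of it. There is an adapted $\psi$ with $M\le C/\gamma$ that equals $1$ on the $\gamma$-neighborhood of this cluster and $0$ on the $\gamma$-neighborhoods of the others.

Where $\varrho(U)\le\gamma$ we have $\tr(\psi(U)H)=N'h(\lambda)+O(\gamma)$. By \eqref{eq:rho}, the rest of $\Sph^5$ has measure at most $C\eps^2/\gamma^2$. So \eqref{eq:B} gives
\[
\dist(N'h(\lambda),\Z)\le C\Big(\gamma+\eps+\frac{\eps^2}{\gamma^2}+\frac{\eps^{4/3}}\gamma\Big)\le C\gamma,
\]
where the last step uses $\theta<2/3$. Thus every $h(\lambda_i)$ is within $C\gamma$ of an element of $\frac1{N!}\Z$.

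\subsection{Conclusion}
Let $t_1,\dots,t_l\in\frac1{N!}\Z$ be the distinct elements just obtained. They divide the $\lambda_i$ into groups of sizes $N_1,\dots,N_l$. Since $\Lip h\le C$, different groups are at distance at least $4c$, for some $c=c(N)>0$. Choose adapted functions $\psi_j$ with $\Lip\psi_j\le C$, equal to $1$ on the $c$-neighborhood of the $j$-th group and to $0$ on the $c$-neighborhoods of the others. Set
\[
\Pi_j:=\psi_j(U),\qquad H_0:=\sum_jt_j\Pi_j,\qquad Y:=H-H_0.
\]
Where $\varrho(U)<c$, the $\Pi_j$ are mutually orthogonal projections of ranks $N_j$ whose sum is the identity, and $|Y|\le C(\gamma+\varrho(U))$. The rest of $\Sph^5$ has measure at most $C\eps^2$. Consequently
\[
\|Y\|_{L^2}\le C\gamma,\qquad \fint\tr H_0^2=\sum_jN_jt_j^2+O(\eps^2).
\]
Now apply \eqref{eq:B} with $M\le C$. There are integers $d_j$ such that
\[
\fint\tr\Big(\Pi_j\Big(\frac14\hat F-H\Big)\Big)=d_j+O(\eps^{4/3}).
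\]
The left side also equals $-N_jt_j+O(\gamma)$. Both $d_j$ and $N_jt_j$ lie in $\frac1{N!}\Z$, so $d_j=-N_jt_j$. Average the identity
\[
\tr\Big(\frac12H\hat F-H^2\Big)=2\tr\Big(H_0\Big(\frac14\hat F-H\Big)\Big)+\tr H_0^2+\frac12\tr(Y\hat F)-\tr Y^2.
\]
Since $\eps^{4/3}+\eps\gamma\le2\gamma^2$, we obtain
\[
\fint\tr\Big(\frac12H\hat F-H^2\Big)=2\sum_jt_jd_j+\sum_jN_jt_j^2+O(\gamma^2)=\sum_jt_jd_j+O(\gamma^2).
\]
The last sum lies in $\frac1{N!}\Z$. Together with \eqref{eq:A}, this proves Theorem \ref{thm:loj}.\qed

\section{The slicing argument}\label{sec:slicing}
We return to the setting of Section \ref{sec:prelim}. For $G_2$ and $\Spin(7)$, the instanton equation reduces to the Hermitian Yang--Mills equation on every $6$-plane. The following lemma is a substitute that holds for every $\omega$ satisfying \eqref{eq:bound}.

\begin{lemma}\label{lem:alg}
Let $W$ be a Euclidean space of dimension $6$. Let $\varphi\in\wedge^4W^*$ be such that $q(\beta):=|\beta|^2+\langle\beta\wedge\beta,\varphi\rangle$ is nonnegative on $\wedge^2W^*$. There is an orthogonal complex structure $J$ on $W$ such that, for every unit vector $u$ and every $2$-form $\beta$ with $\iota_u\beta=0$,
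\[
|\iota_{Ju}\beta|^2+2|\beta^+|^2\le4q(\beta).
\]
Here $\beta^+$ is the self-dual part of the restriction of $\beta$ to $\{u,Ju\}^\perp$.
\end{lemma}
\begin{proof}
Put the $2$-form $*\varphi$ in normal form. We get orthogonal oriented planes $W_1,W_2,W_3$, with area forms $\kappa_i$, such that
\[
\varphi=a_1\,\kappa_2\wedge\kappa_3+a_2\,\kappa_3\wedge\kappa_1+a_3\,\kappa_1\wedge\kappa_2.
\]
Reversing the orientation of one plane changes the signs of two coefficients. So we may assume $a_1\ge a_2\ge|a_3|$. From $q(\kappa_2-\kappa_3)\ge0$ we get $a_1\le1$. From $q(\kappa_1+\kappa_2-\kappa_3)\ge0$ we get $2(a_1+a_2-a_3)\le3$, so $a_3\ge-1/2$. Hence $|4a_i-1|\le3$ for each $i$.

Let $J$ be the positive rotation by a right angle on each $W_i$, and write $u=\sum u_i$ with $u_i\in W_i$. Let $\Gamma\in u^\perp$ be the Hodge dual of $\beta\wedge\beta$ in $u^\perp$. Then
\[
q(\beta)=|\beta|^2+\Big\langle\Gamma,\sum_ia_iJu_i\Big\rangle,\qquad |\iota_{Ju}\beta|^2+2|\beta^+|^2=|\beta|^2+\langle\Gamma,Ju\rangle.
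\]
The form $\beta$ has rank at most $4$, so $|\Gamma|\le|\beta|^2$. The difference of the two sides of the claimed inequality is therefore
\[
3|\beta|^2+\Big\langle\Gamma,\sum_i(4a_i-1)Ju_i\Big\rangle\ge0.\qedhere
\]
\end{proof}

For a linear subspace $V\subset\R^n$ of dimension $n-6$, with orthonormal basis $\{v_a\}$, define
\[
D(x,r,V):=\cW(x,r)+r^{4-n}\sum_a\int_{B_r(x)}\nu(v_a,v_a).
\]

\begin{proposition}[Density estimate]\label{prop:slice}
For every $\theta\in(0,2/3)$ there is $C$ such that, for all $x\in K$, $0<r\le r_*$ and all $V$,
\[
\dist\Big(\Theta(x,r),\frac{4\pi^2}{N!}\Z\Big)\le C\,D(x,10r,V)^\theta.
\]
\end{proposition}
\begin{proof}
Write $D:=D(x,10r,V)$, so that $r\le D\le C$. After an affine change of coordinates and a rescaling by $r$, we may work at the origin and at unit scale. On $B_4$ the metric then differs from the Euclidean one by $O(r)$, and $\omega$ differs from a constant form by $O(r)$. The constant in \eqref{eq:stat} becomes $Cr$. Freezing the coefficients thus causes errors of size $O(D)$. Let $q_0\ge0$ be the form \eqref{eq:bound} at the origin.

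Write points as $(y,z)\in V\times V^\perp$, and put $\rho:=|z|$. Since $z=R_0-y$, we have
\begin{equation}\label{eq:small}
\mu(B_4)\le C,\qquad \int_{B_4}\Big(\nu(z,z)+\sum_a\nu(v_a,v_a)\Big)\le CD.
\end{equation}

\emph{Step 1: moving the weight away from $V$.} Fix $b\in C_c^\infty((1,2))$ with $\int b(\rho)\rho\,d\rho=1$, and set
\begin{gather*}
w_0(y,\rho):=\eta(|y|^2+\rho^2),\qquad w(y,\rho):=b(\rho)\int_0^\infty w_0(y,t)\,t\,dt,\\
\psi(y,\rho):=\rho^{-2}\int_0^\rho(w_0-w)(y,t)\,t\,dt.
\end{gather*}
The function $\psi$ is smooth in $(y,\rho^2)$ and supported in $\{|y|\le1,\ \rho\le2\}$. It satisfies $2\psi+\rho\,\partial_\rho\psi=w_0-w$. Apply \eqref{eq:stat} to $X=\psi z$. This gives
\[
\int(6\psi+\rho\,\partial_\rho\psi)\,d\mu=4\int\psi\,d\mu-2\sum_a\int\psi\,\nu(v_a,v_a)+2\int\nu(\nabla\psi,z)+O(r).
\]
The Euclidean gradient of $\psi$ is a combination of $z$ and the $v_a$ with bounded coefficients. By \eqref{eq:small},
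\begin{equation}\label{eq:move}
\Theta(x,r)=\int w_0\,d\mu=\int w\,d\mu+O(D).
\end{equation}

\emph{Step 2: the slices.} Fix $k$ large and write $F:=F_k$. Put
\[
e^2:=q_0(F)+|\iota_zF|^2+\sum_a|\iota_{v_a}F|^2.
\]
By Definition \ref{def:ideal}, \eqref{eq:small} and \eqref{eq:move}, we can choose $k$ so that
\begin{equation}\label{eq:k}
\int_{B_3}|F|^2\le C,\qquad \int_{B_3}e^2\le CD,\qquad \Theta(x,r)=\int w|F|^2+O(D).
\end{equation}
Identify $V^\perp$ with $\C^3$ by applying Lemma \ref{lem:alg} to the restriction of $q_0$. Let $O:=\{(y,\rho):|y|<2,\ 1<\rho<2\}$, and let $B_{y,\rho}$ be the pullback of $A_k$ under $\Sph^5\ni p\mapsto(y,\rho p)$. For almost every $(y,\rho)\in O$, this connection is admissible by Eilenberg's inequality. It is also closed. Indeed, the mollifications of $Q_{A_k}$ are closed, and a subsequence converges in $L^1$ on almost every slice.

Let $F'$ be the part of $F$ tangent to the slice. Then $|F-F'|\le Ce$, and hence $q_0(F')\le Ce^2$ because $q_0\ge0$. Let $E(y,\rho)$ be the integral of $e^2$ over the slice, so that $\int_OE\le CD$. Lemma \ref{lem:alg} and \eqref{eq:split} give
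\begin{equation}\label{eq:slices}
\cD(B_{y,\rho})\le CE(y,\rho),\qquad \int_{\{y\}\times\partial B_\rho}|F|^2=\rho\,\chi(y,\rho)+O(E(y,\rho)),
\end{equation}
where $\chi(y,\rho):=\chi(B_{y,\rho})$.

\emph{Step 3: $\chi$ is almost constant.} Let $\partial$ be a coordinate vector field on $O$. Since $Q_{A_k}$ is closed on $O\times\Sph^5$, we have, in the sense of distributions on $O$,
\[
\partial\chi=\int_{\Sph^5}d\alpha\wedge\iota_\partial Q_{A_k}=2\int_{\Sph^5}\tr\big(\iota_\partial F\wedge F_{B_{y,\rho}}\wedge d\alpha\big).
\]
Here $|\iota_\partial F|\le Ce$. The wedge product of $d\alpha$ with an anti-self-dual form on $\ker\alpha$ vanishes, so Lemma \ref{lem:alg} also gives $|F_{B_{y,\rho}}\wedge d\alpha|\le Ce$. Thus $|\nabla\chi|\le CE$. If $\bar\chi$ is the mean of $\chi$ over $O$, the Poincar\'e inequality gives
\[
\int_O|\chi-\bar\chi|\le CD.
\]
By Chebyshev's inequality, there is a closed admissible slice with
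\[
\YM(B_{y,\rho})\le C,\qquad \cD(B_{y,\rho})\le CD,\qquad |\chi(y,\rho)-\bar\chi|\le CD.
\]
Theorem \ref{thm:loj} then shows that $\bar\chi$ is within $CD^\theta$ of $\frac{8\pi^3}{N!}\Z$. Finally, by \eqref{eq:k}, \eqref{eq:slices} and the normalization of $\eta$,
\[
\Theta(x,r)=\bar\chi\int_Ow\rho\,d\rho\,dy+O(D)=\frac{\bar\chi}{2\pi}+O(D).\qedhere
\]
\end{proof}

\section{Proof of the uniqueness of tangent cones}\label{sec:unique}

\subsection{The exceptional set}
The next statement uses only Proposition \ref{prop:mono}.

\begin{proposition}\label{prop:cover}
For every $p>0$ there is $Z_p\subset K$ with $\dim_\Haus Z_p\le n-7$ and the following property. Suppose that $x\in K\smallsetminus Z_p$ and that
\[
f(x,r)=O(|\log r|^{-p_0})\qquad\text{as }r\downarrow0,
\]
for some $p_0\ge0$ with $p<p_0+1$. Then there is $C$ such that, for every small $r$, there are $s\in[r,r_*]$ and an $(n-6)$-plane $V$ with
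\[
D(x,10s,V)\le C|\log r|^{-p}.
\]
\end{proposition}
\begin{proof}
Fix an integer $m\ge100$. Put $\delta:=1/m$, $r_j:=\delta^jr_*$ and
\[
\Delta_j(x):=f(x,r_{j-1})-f(x,r_j),\qquad j\ge1.
\]
By \eqref{eq:pinch}, $\cW(x,11r_j)\le C\Delta_j(x)$.

\emph{Cone splitting.} Let $x_0,\dots,x_{n-6}\in K$ have mutual distances at most $r_j$ and satisfy $\Delta_j(x_i)\le\lambda$. Suppose that each $x_i$ with $i\ge1$ has distance at least $\delta r_j$ from the affine span of its predecessors. The constant vector fields
\[
x_i-x_0=R_{x_0}-R_{x_i}
\]
span an $(n-6)$-plane $V$. Every unit vector in $V$ is a combination of them with coefficients at most $C(m,n)/r_j$. Since $\nu$ is a nonnegative form, there is a constant $C_m$ such that
\begin{equation}\label{eq:cone}
D(x_0,10r_j,V)\le C_m\lambda.
\end{equation}
Define
\[
E_j(\lambda):=\{x\in K:\Delta_j(x)\le\lambda\ \text{ and }\ D(x,10r_j,V)>C_m\lambda\text{ for every }V\}.
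\]
By \eqref{eq:cone}, a subset of $E_j(\lambda)$ of diameter at most $r_j$ lies within $\delta r_j$ of an affine plane of dimension $n-7$. So it can be covered by $c_n\delta^{7-n}$ sets of diameter at most $r_{j+1}$. An arbitrary set of diameter at most $r_j$ can be covered by $c_n\delta^{-n}$ such sets. Here $c_n\ge1$ depends only on $n$.

\emph{Covering.} Let $Z^{m,\ell}$ be the set of points that belong to $E_j(\ell^{-p})$ for at least $(1-2\delta)\ell$ of the indices $j\in\{1,\dots,\ell\}$. There are at most $2^\ell$ possible sets of indices. For each of them we subdivide successively at the scales $r_1,\dots,r_\ell$. This covers $Z^{m,\ell}$ by at most
\[
C(m)\big(2c_n\,\delta^{7-n-2n\delta}\big)^\ell
\]
sets of diameter at most $\delta^\ell r_*$. Summing over $\ell$ shows that
\[
\dim_\Haus\Big(\limsup_{\ell\to\infty}Z^{m,\ell}\Big)\le n-7+\frac{2n}m+\frac{\log(2c_n)}{\log m}.
\]
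Hence $Z_p:=\bigcap_{m\ge100}\limsup_\ell Z^{m,\ell}$ has dimension at most $n-7$.

\emph{Choice of scale.} Let $x$ be as in the statement. For some $m$ and all large $\ell$, more than $2\delta\ell$ indices $j\le\ell$ satisfy $x\notin E_j(\ell^{-p})$. At most $\delta\ell$ of them satisfy $j\le\delta\ell$. The number of indices $j>\delta\ell$ with $\Delta_j(x)>\ell^{-p}$ is at most
\[
\ell^pf(x,r_{\lfloor\delta\ell\rfloor})=O(\ell^{p-p_0})=o(\ell).
\]
So for all large $\ell$ there is $j\le\ell$ with $\Delta_j(x)\le\ell^{-p}$ and $x\notin E_j(\ell^{-p})$. This means that $D(x,10r_j,V)\le C_m\ell^{-p}$ for some $V$. Given a small $r$, choose $\ell$ with $r_{\ell+1}<r\le r_\ell$ and take $s:=r_j$.
\end{proof}

We set $Z:=\bigcup_pZ_p$, where $p$ ranges over the positive rationals. Then $\dim_\Haus Z\le n-7$.

\subsection{Decay of the density ratio}
\begin{proposition}\label{prop:decay}
If $x\in K\smallsetminus Z$, then $\Theta(x)\in\frac{4\pi^2}{N!}\Z$, and $f(x,r)=O(|\log r|^{-p_0})$ for every $p_0<2$.
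\end{proposition}
\begin{proof}
Suppose that $f(x,r)=O(|\log r|^{-p_0})$ for some $p_0\ge0$. This is true for $p_0=0$. Let $p\in(0,p_0+1)$ be rational and let $\theta\in(0,2/3)$. Take $s=s(r)\ge r$ from Proposition \ref{prop:cover}. Since $s\le D(x,10s,V)$, Proposition \ref{prop:slice} gives
\[
s+\dist\Big(\Theta(x,s),\frac{4\pi^2}{N!}\Z\Big)\le C|\log r|^{-\theta p}.
\]
Letting $r\downarrow0$ shows that $\Theta(x)\in\frac{4\pi^2}{N!}\Z$. For small $r$, the element of this discrete set nearest to $\Theta(x,s)$ is $\Theta(x)$. Therefore
\[
f(x,r)\le f(x,s)\le C|\log r|^{-\theta p}.
\]
The supremum $p_*\in[0,\infty]$ of the possible exponents $p_0$ thus satisfies $p_*\ge\frac23(p_*+1)$. Hence $p_*\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x\in K\smallsetminus Z$ and $\sigma\in(0,1/2)$. By \eqref{eq:pinch} and Proposition \ref{prop:decay},
\[
\int_0^r\cW(x,t)\,\frac{dt}t\le Cf(x,4r)\le C|\log r|^{-1-2\sigma}.
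\]
We sum over intervals that are dyadic in $|\log t|$, as in \cite[Appendix A]{CP}. For large $T$, Cauchy--Schwarz gives
\[
\int_{e^{-2T}}^{e^{-T}}\cW(x,t)^{1/2}\,\frac{dt}t\le CT^{-\sigma}.
\]
Taking $T=2^i|\log r|$ and summing over $i\ge0$, we obtain
\[
\int_0^r\cW(x,t)^{1/2}\,\frac{dt}t\le C|\log r|^{-\sigma}.
\]
Parts (i) and (ii) now follow from Proposition \ref{prop:crit}.

It remains to prove the symmetry statement in (iii). The measures $\mu_{x,r}$ converge as $r\downarrow0$, so their limit $\mu_\infty$ is homogeneous. By Proposition \ref{prop:cover} there are $s_i\downarrow0$ and planes $V_i\to V$ with $D(x,10s_i,V_i)\to0$. Apply \eqref{eq:stat} at scale $s_i$ to $X=\phi v$ with $v\in V$. In the limit, $\partial_v\mu_\infty=0$ on $B_1$, and hence everywhere by homogeneity.

Let $(A_\infty,\mu_\infty)$ be a tangent cone. Along a subsequence of its scales, the rescalings of $\nu$ converge to a form $\nu_\infty$. The pair $(\mu_\infty,\nu_\infty)$ satisfies \eqref{eq:stat}, and hence \eqref{eq:mono}, without error terms. The density ratios of $\mu_\infty$ at each $v\in V$ are constant, so $\nu_\infty(R_v,R_v)=0$. Hence $F_{A_\infty}$ annihilates $R_0$ and $V$. It also satisfies $q_0(F_{A_\infty})=0$, where $q_0$ is the form \eqref{eq:bound} at $x$. Apply Lemma \ref{lem:alg} on the $g(x)$-orthogonal complement of $V$, with $u=z/|z|$. It shows that $F_{A_\infty}$ is an anti-self-dual form on the complex plane $\{u,Ju\}^\perp$. Such a form is primitive and of type $(1,1)$.
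\end{proof}

\appendix
\section{From density decay to uniqueness}\label{sec:app}
The following criterion is standard for smooth or Sobolev connections; see \cite[Appendix A]{CP}. We check it for ideal connections.

\begin{proposition}\label{prop:crit}
Let $x\in K$ and $R\ge1$. Let $d_R$ be defined as $d$, with $B_R$ in place of $B_1$. For $0<s<r\le r_*/R$,
\[
d_R\big((A_{x,r},\mu_{x,r}),(A_{x,s},\mu_{x,s})\big)\le C_R\int_{Rs}^{Rr}\cW(x,t)^{1/2}\,\frac{dt}t.
\]
If the integral converges at $0$, then $\mu_{x,r}$ converges as $r\downarrow0$, and any two tangent connections at $x$ are smoothly gauge equivalent where both are defined.
\end{proposition}
\begin{proof}
Let $\phi\in C^1_c(B_R)$ with $|\nabla\phi|\le1$. Apply \eqref{eq:radial} to $\phi\circ\tau_{x,t}^{-1}$. Cauchy--Schwarz for $\nu$ and the bound $\mu(B_{Rt}(x))\le C_Rt^{n-4}$ give
\[
\Big|t\frac d{dt}\int\phi\,d\mu_{x,t}\Big|\le C_R\,\cW(x,Rt)^{1/2}.
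\]
This proves the statements on the measures.

Let $\Sigma$ be the set of $z\in B_R$ such that $x+tz\in S_A$ for some $t\in[s,r]$. It is relatively closed and has finite $\Haus^{n-3}$ measure. Outside $\Sigma$, parallel transport along $t\mapsto x+tz$ identifies the bundles of the connections $A_{x,t}$ for $s\le t\le r$. Under this identification,
\[
\partial_tA_{x,t}=t^{-1}\tau_{x,t}^*(\iota_{R_x}F_A),\qquad \|\partial_tA_{x,t}\|_{L^2(B_R)}\le C_R\,t^{-1}\cW(x,Rt)^{1/2}.
\]
Integrating gives an isomorphism $u$ with the required bound on $\|u^*A_{x,r}-A_{x,s}\|_{L^2}$. Regard $u$ as a homomorphism of the associated Hermitian bundles. Then this norm is $\|\nabla u\|_{L^2}$. Since $u$ is bounded and $\Haus^{n-1}(\Sigma)=0$, it is of class $W^{1,2}_{\mathrm{loc}}$ wherever both bundles are defined. This proves the estimate.

Let $A_\infty$ and $A'_\infty$ be tangent connections along the scales $r_i$ and $s_i$. Let $O$ be a connected open set compactly contained in $\R^n\smallsetminus(S_{A_\infty}\cup S_{A'_\infty})$. Compose the radial transport between the scales $r_i$ and $s_i$ with the isomorphisms that define the two limits. We obtain isomorphisms $u_i$ between the two limit bundles over $O$. They are smooth outside closed sets of zero $\Haus^{n-1}$ measure, and $\|\nabla u_i\|_{L^2(O)}\to0$ with respect to the limit connections. So they lie in $W^{1,2}(O)$, and a subsequence converges to a parallel isomorphism of $G$-bundles, which is smooth.

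The set $\R^n\smallsetminus(S_{A_\infty}\cup S_{A'_\infty})$ is connected, so it is exhausted by such sets $O$. A parallel isomorphism is determined by its value at one point, and $G$ is compact. Passing to a further subsequence therefore gives a parallel isomorphism on the whole set.
\end{proof}

\end{document}
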